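\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{corollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
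\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Cut-off for the ferromagnetic Ising model]{Glauber dynamics for the ferromagnetic Ising model: cut-off on transitive graphs and at bounded susceptibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Glauber dynamics for the Ising model on any sequence of transitive graphs has a cut-off, with window of order $n$, whenever its mixing time is $O(n\log n)$. This was conjectured by Peres, and was proved for the complete graph by Levin, Luczak and Peres. More generally, we prove cut-off for all ferromagnetic Ising models with bounded local fields and bounded susceptibility, with no assumption on the geometry. In particular, there is a cut-off on all graphs of maximum degree $\Delta$ throughout the uniqueness regime of the $\Delta$-regular tree.
\end{abstract}

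\maketitle

\section{Introduction}

\subsection{The model and its dynamics}

Let $V$ be a set of $n$ sites and let $\Omega=\{-1,1\}^V$. Fix a symmetric matrix $J$ with non-negative entries and zero diagonal, and a vector $H\in\R^V$. The \emph{Ising model} with couplings $J$ and external field $H$ is the probability measure
\[
 \mu(\sigma)\propto\exp\Big(\frac12\sum_{v,w}J(v,w)\sigma(v)\sigma(w)+\sum_vH(v)\sigma(v)\Big).
\]
The Ising model \emph{on a graph} at inverse temperature $\beta\ge0$ is the case in which $H=0$ and $J$ is $\beta$ times the adjacency matrix. Writing $\langle\cdot\rangle_J$ for expectation in zero field, the \emph{susceptibility} is
\[
 \chi=\max_v\sum_w\langle\sigma(v)\sigma(w)\rangle_J .
\]

One step of the \emph{Glauber dynamics} picks a uniform site $v$ and resamples its spin, making it $+1$ with probability
\[
 p_v(\sigma)=\frac{1+\tanh S^v(\sigma)}2,\qquad S^v(\sigma)=H(v)+\sum_wJ(v,w)\sigma(w).
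\]
This chain is reversible for $\mu$. We denote its transition matrix by $\Pi$.

\subsection{Fast mixing and cut-off}

For a sequence of models with $n\to\infty$, put
\[
 d_n(t)=\max_{x\in\Omega}\|\Pi^{\lfloor t\rfloor}(x,\cdot)-\mu\|_{\TV},\qquad
 \tmix(n)=\min\{t:d_n(t)\le1/4\}.
\]
There is a \emph{cut-off} at $t_n$ with \emph{window} $w_n=o(t_n)$ if
\[
 \lim_{\gamma\to\infty}\liminf_{n\to\infty}d_n(t_n-\gamma w_n)=1,\qquad
 \lim_{\gamma\to\infty}\limsup_{n\to\infty}d_n(t_n+\gamma w_n)=0 .
\]
Levin, Luczak and Peres (2010) proved that on the complete graph with couplings $\beta/n$, where $\beta<1$, there is a cut-off at $[2(1-\beta)]^{-1}n\log n$ with window $n$. Their theorem is a special case of the following statement, which is Conjecture~1 of their paper.

\begin{conjecture}[Peres]
For the Ising model on a sequence of transitive graphs, $\tmix(n)=O(n\log n)$ implies cut-off.
\end{conjecture}

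Ding, Lubetzky and Peres (2009) extended the analysis of the complete graph up to the critical window. Lubetzky and Sly (2013, 2014) proved cut-off on lattices under strong spatial mixing, and on bounded-degree graphs of subexponential growth under a log-Sobolev assumption. With their method of information percolation they then treated tori up to the critical temperature (2016), and arbitrary graphs of maximum degree $\Delta$ when $\beta\Delta$ is below a small absolute constant (2017).

Pedrotti and Salez (2025, 2026) gave general criteria for cut-off. They verified them through curvature bounds for a variant of the Glauber dynamics, again for small $\beta\Delta$. For recent results on other spin systems, see Sly and Yang (2026) and OpenAI (2026). To our knowledge, cut-off for the Ising model on general graphs of exponential growth has been known only at sufficiently high temperature.

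\subsection{Results}

We prove the conjecture in full, with the same window as on the complete graph.

\begin{maintheorem}\label{thm.transitive}
Let $G_n$ be a vertex-transitive graph on $n$ vertices and let $\beta_n\ge0$. If the Glauber dynamics for the Ising model on $G_n$ at inverse temperature $\beta_n$ has $\tmix(n)=O(n\log n)$, then it has a cut-off with window $n$.
\end{maintheorem}

Theorem~\ref{thm.transitive} is an immediate consequence of the next two results. The first requires no symmetry. Call a model \emph{$K$-subcritical} if
\[
 \max_v\Big(|H(v)|+\sum_wJ(v,w)\Big)\le K\qquad\text{and}\qquad\chi\le K .
\]

\begin{maintheorem}\label{thm.general}
Fix $K$. For any sequence of $K$-subcritical Ising models with $n\to\infty$, the Glauber dynamics has a cut-off with window $n$. Its location satisfies $\frac12n\log n-Cn\le t_n\le Cn\log n$, where $C$ depends only on $K$.
\end{maintheorem}

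\begin{maintheorem}\label{thm.converse}
Let $G_n$ be a vertex-transitive graph on $n$ vertices, of degree $\Delta_n$, and let $\beta_n\ge0$. Then $\tmix(n)=O(n\log n)$ if and only if both $\beta_n\Delta_n$ and the susceptibility stay bounded.
\end{maintheorem}

The correlation $\langle\sigma(v)\sigma(w)\rangle_J$ is at most the sum, over self-avoiding paths from $v$ to $w$, of the product of $\tanh J$ along the path (Fisher 1967). Hence Theorem~\ref{thm.general} has the following consequence.

\begin{corollary}
Fix $\varepsilon>0$. On any sequence of graphs with $n\to\infty$ vertices and maximum degrees $\Delta_n\ge2$, the Glauber dynamics has a cut-off with window $n$ provided $(\Delta_n-1)\tanh\beta_n\le1-\varepsilon$.
\end{corollary}

Above this threshold, the mixing time on random regular graphs is exponential; see Mossel and Sly (2013).

\begin{remark}
The case $\beta=0$ shows that the order of the window cannot be reduced in general. Our proof gives the location $t_n$ only up to a constant factor. In this respect the earlier results on complete graphs, on tori and at very high temperature are more precise.
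\end{remark}

Pedrotti and Salez (2026) showed that cut-off follows from a Poincar\'e inequality that holds uniformly for the laws of the chain at all times. Our main task is to prove such an inequality without curvature. Section~\ref{sec.prelim} sets up a coupling, and shows that the chain started from all plus is dominated by an Ising measure in an exponentially decaying field. Section~\ref{sec.support} shows that a given initial spin is exponentially unlikely to have any effect at time $t$, whatever the other initial spins are. Section~\ref{sec.cutoff} deduces the Poincar\'e inequality and Theorem~\ref{thm.general}. Theorem~\ref{thm.converse} is proved in Section~\ref{sec.transitive} by a separate argument, and Section~\ref{sec.conj} lists open problems.

\section{Preliminaries}\label{sec.prelim}

In Sections~\ref{sec.prelim}--\ref{sec.cutoff} the model is $K$-subcritical. The positive constants $c$ and $C$ depend only on $K$ and may change from line to line.

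\subsection{Continuous time}

Until Section~\ref{sec.discrete} we work with the chain $(X_t)$ in which each site is updated at rate $1$. Its generator is $L=n(\Pi-I)$ and its semigroup is $P_t=e^{tL}$.

For $y\in\Omega$, let $y^v$ be $y$ with the spin at $v$ flipped, and let $y^{v\pm}$ be $y$ with that spin set to $\pm1$. Let $c_v(y)\in[c,1]$ be the rate of the move $y\to y^v$. We write $\sigma_w$ for the function $y\mapsto y(w)$, and $M=\sum_w\sigma_w$. Put $\nabla_vg(y)=g(y^{v+})-g(y^{v-})$ and
\[
 |\nabla g|^2=\sum_v(\nabla_vg)^2,\qquad\Gamma g=\sum_vc_v(\nabla_vg)^2,\qquad\|g\|_\nabla=\sum_v\|\nabla_vg\|_\infty .
\]
The Dirichlet form is
\[
 \cE(f,g)=-\mu(fLg)=\sum_v\mu\big(p_v(1-p_v)\nabla_vf\,\nabla_vg\big),
\]
so that $\cE(g,g)=\frac12\mu(\Gamma g)$. Differentiating $P_{t-u}(P_ug)^2$ in $u$ gives
\begin{equation}\label{eq.variance}
 \var_y\big(g(X_t)\big)=\int_0^tP_{t-u}\Gamma(P_ug)(y)\,du .
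\end{equation}
Let $\mu_h$ and $p_v^h$ be the measure and the update probabilities obtained by adding the constant $h$ to the field. Since $\mu_h$ is stationary for its own dynamics,
\begin{equation}\label{eq.tilt}
 -\mu_h(Lg)=\sum_v\mu_h\big((p_v^h-p_v)\nabla_vg\big).
\end{equation}

\subsection{Known inequalities}

We write $\preceq$ for stochastic domination, and use the FKG, Holley and Griffiths inequalities freely. Two more recent results are needed.

Ding, Song and Sun (2023, Corollary 1.3) proved that $\cov(\sigma_v,\sigma_w)\le\langle\sigma_v\sigma_w\rangle_J$ for ferromagnetic couplings $J$ and any field with values in $[-\infty,\infty]$. By the Griffiths and FKG inequalities, it follows that
\begin{equation}\label{eq.dss}
 0\le\cov(\sigma_v,M)\le\chi
\end{equation}
for any couplings $0\le J'\le J$, any field, and any pinning of spins.

Bauerschmidt and Dagallier (2024, Theorem 1.1) considered measures proportional to $\exp(-\frac b2\langle\sigma,A\sigma\rangle+\langle H,\sigma\rangle)$, where $A$ is positive definite, has non-positive off-diagonal entries, and has operator norm at most $1$. They proved that
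\[
 \ent_\mu(g^2)\le\big(\tfrac12+be^{2b\chi}\big)\mu(|\nabla g|^2).
\]
Taking $b=3K$ and $A=(2KI-J)/(3K)$ gives $\ent_\mu(g^2)\le C\cE(g,g)$. By hypercontractivity (Diaconis and Saloff-Coste 1996),
\begin{equation}\label{eq.hyper}
 \|P_tg\|_{L^r(\mu)}\le\|g\|_{L^2(\mu)}\qquad\text{for }r\ge2\text{ and }t\ge C\log r .
\end{equation}

\subsection{Monotone coupling}\label{sec.coupling}

Degrees may be unbounded, so we need an update rule that inspects few sites. Lubetzky and Sly (2017) use a different rule for the same purpose.

Give each site $w$ an independent rate-one Poisson process of \emph{rings} on $\R$. Each ring at $w$ carries an independent \emph{mark}, which is a sequence of i.i.d.\ rounds $(\xi_i,Q_i)$. The sign $\xi_i$ equals $\pm1$ with probability proportional to $e^{\pm H(w)}$. Independently of it, the set $Q_i$ contains each site $v$ independently with probability $1-e^{-2J(v,w)}$. In configuration $y$, round $i$ is \emph{accepted} if $y(v)=\xi_i$ for all $v\in Q_i$. The new spin at $w$ is the sign of the first accepted round.

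A round has sign $\xi$ and is accepted with probability proportional to $e^{\xi S^w(y)}$, so this is a Glauber update. The new spin is an increasing function of $y$, because raising $y$ helps positive rounds and hinders negative ones.

A round with $Q_i=\emptyset$ is always accepted. Let $Q$ be the union of the sets preceding the first empty one. We say that the ring \emph{queries} the sites of $Q$. The ring is \emph{oblivious} if $Q_1=\emptyset$, and then its \emph{sign} is $\xi_1$.

We have $\theta:=\P(Q_1=\emptyset)\ge e^{-2K}$. Conditioned to be non-empty, or to contain a given site, $Q_i$ has size dominated by $1+\mathrm{Poisson}(2K)$. Summing over the number $j$ of rounds before the first empty one gives $\E e^{c|Q|}\le C$ and
\begin{equation}\label{eq.query}
 \E\big[\one\{v\in Q\}|Q|\big]\le2J(v,w)(1+2K)\sum_{j\ge1}j^2\theta(1-\theta)^{j-1}\le CJ(v,w).
\end{equation}

For a time interval $I$, let $\Phi_I:\Omega\to\Omega$ be the increasing random map that performs the updates in $I$. The \emph{cone} $\cC_I(w)$ is the set of sites $v$ for which there are sites $v=z_0,\dots,z_N=w$, with $N\ge0$, and rings at $z_1,\dots,z_N$ at increasing times in $I$, such that the $j$th ring queries $z_{j-1}$. The event $\{\cC_I(w)=W\}$ depends only on the rings and marks at sites of $W$. On this event, $\Phi_I(y)(w)$ is determined by those rings and marks and by $y|_W$.

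We abbreviate the subscript $(0,t]$ to $t$. The chains started from all plus and all minus, and their disagreement set, are
\[
 X_t^\pm=\Phi_t(\pm\one),\qquad D_t=\{w:X_t^+(w)\ne X_t^-(w)\}.
\]
In place of graph distance we use the symmetric matrix $R=\sum_{j\ge0}(J/2K)^j$. Its row sums are at most $2$, and entrywise $R\ge I$ and $JR=RJ\le2KR$.

\begin{lemma}\label{lem.cone}
For all $T,m\ge0$ and $v,w\in V$,
\begin{align*}
 \E\big[\one\{v\in\cC_T(w)\}\,|\cC_T(w)|\big]&\le e^{CT}R(v,w),\\
 \P(|\cC_T(w)|>m)&\le C\exp(-cme^{-CT}).
\end{align*}
\end{lemma}

\begin{proof}
Read backwards in time, the cone is a Markov chain started from $\{w\}$, in which each member adds a query set at rate $1$. Let $\alpha(W)=\sum_{z\in W}R(v,z)$. Adding $Q$ to $W$ increases $\alpha(W)|W|$ by at most
\[
 \alpha(Q)|W|+\alpha(W)|Q|+\alpha(Q)|Q| .
\]
For a ring at $z$, \eqref{eq.query} gives $\E[\alpha(Q)|Q|]\le CR(v,z)$. So the drift of $\alpha(W)|W|$ is at most $C\alpha(W)|W|$. Since $\alpha(W)\ge\one\{v\in W\}$, the first bound follows.

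For small $\zeta>0$ we have $\E e^{\zeta|Q|}-1\le C\zeta$. Thus $\exp(ce^{-Ct}|W_t|)$ is a supermartingale for the backward chain $(W_t)$, which gives the second bound.
\end{proof}

In particular, $0\le\nabla_vP_T\sigma_w\le2e^{CT}R(v,w)$.

\subsection{A path coupling bound}

A \emph{cost} is a function $\kappa\ge0$ on ordered pairs $x\le x'$ such that $\kappa(x,x)=0$ and
\[
 \kappa(x,x'')\le\kappa(x,x')+\kappa(x',x'')\qquad\text{whenever }x\le x'\le x''.
\]
Write $\kappa_u(y)=\kappa(y^{u-},y^{u+})$. The next lemma is a form of path coupling (Bubley and Dyer 1997) in which the single-site costs are averaged over the law of one copy of the chain.

\begin{lemma}\label{lem.path}
For every cost $\kappa$, the function $\varphi_v(t,y)=\E\,\kappa(\Phi_t(y^{v-}),\Phi_t(y^{v+}))$ satisfies
\[
 \varphi_v(t,y)\le e^{Ct}\sum_uR(v,u)\big(P_t\kappa_u^2(y)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The function $\kappa^t(x,x')=\E\,\kappa(\Phi_t(x),\Phi_t(x'))$ is again a cost. Consider the effect of a first ring on the pair $(y^{v-},y^{v+})$. A ring at $v$ merges the pair. A ring at $u\ne v$ gives both configurations the same spin at $u$, except with probability $\nabla_vp_u(y)\le J(v,u)$. In the exceptional case they differ at both $u$ and $v$. The value of $\kappa^t$ is then at most each of
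\[
 \varphi_v(t,y^{u+})+\varphi_u(t,y^{v-})\qquad\text{and}\qquad\varphi_v(t,y^{u-})+\varphi_u(t,y^{v+}).
\]
Use the first bound if $y(v)=1$ and the second if $y(v)=-1$. In both cases the total weight of $\varphi_v(t,y^{u+})$ is $p_u(y)$, and that of $\varphi_v(t,y^{u-})$ is $1-p_u(y)$. The backward equation therefore gives
\begin{equation}\label{eq.sub}
 (\partial_t-L)\varphi_v(t,y)\le\sum_uJ(v,u)\varphi_u(t,y^v).
\end{equation}

Let $\psi_u=(P_t\kappa_u^2+\varepsilon)^{1/2}$ with $\varepsilon>0$. A direct computation shows that
\[
 (\partial_t-L)\psi_u(y)=\sum_zc_z(y)\frac{(\psi_u(y^z)-\psi_u(y))^2}{2\psi_u(y)}\ge2K\psi_u(y^v)-C\psi_u(y).
\]
For the inequality, keep only the term $z=v$ and use $c_v\ge c$. Since $JR\le2KR$, the functions $e^{Ct}\sum_uR(v,u)\psi_u$ satisfy \eqref{eq.sub} with the inequality reversed. They dominate $\varphi_v$ at $t=0$. The linear system in \eqref{eq.sub} has non-negative off-diagonal coefficients, so they dominate $\varphi_v$ at all times. Let $\varepsilon\to0$.
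\end{proof}

Taking $\kappa(x,x')=|g(x')-g(x)|$, we obtain, for every $g$,
\begin{equation}\label{eq.gradient}
 |\nabla_vP_tg|\le e^{Ct}\sum_uR(v,u)\big(P_t(\nabla_ug)^2\big)^{1/2},\qquad
 |\nabla P_tg|^2\le4e^{2Ct}P_t|\nabla g|^2 .
\end{equation}

\subsection{Domination by a decaying field}

\begin{lemma}\label{lem.russo}
For every increasing $g$ and every $h$, $\cov_{\mu_h}(g,M)\le C\sum_v\mu_h(\nabla_vg)$.
\end{lemma}

\begin{proof}
We use stochastic localization, in the spirit of Chen and Eldan (2022) and Bauerschmidt and Dagallier (2024). The matrix $\Sigma=J+KI$ is positive semidefinite, with non-negative entries and row sums at most $2K$. Sample $\sigma$ from $\mu_h$ and observe $Y_t=t\Sigma\sigma+\Sigma^{1/2}B_t$ for $t\le1$, where $B$ is an independent Brownian motion in $\R^V$.

Given the observations up to time $t$, the law of $\sigma$ is the Ising measure with couplings $(1-t)J$ and field $H+h+Y_t$. Write $\cov_t$ for covariance under it. The conditional mean of $g$ is a martingale with differential $\langle\cov_t(g,\sigma),\Sigma^{1/2}d\widetilde B_t\rangle$, where $\widetilde B$ is a Brownian motion. Hence
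\begin{align*}
 -\frac d{dt}\E\cov_t(g,M)&=\E\sum_{v,w}\cov_t(g,\sigma_v)\Sigma(v,w)\cov_t(\sigma_w,M)\\
 &\le2K\chi\,\E\cov_t(g,M).
\end{align*}
The inequality uses \eqref{eq.dss} and $\cov_t(g,\sigma_v)\ge0$. Thus $\cov_{\mu_h}(g,M)\le e^{2K\chi}\E\cov_1(g,M)$.

At time $1$ the conditional law is a product measure. So $\cov_1(g,\sigma_v)$ is at most half the conditional mean of $\nabla_vg$. Taking expectations completes the proof.
\end{proof}

\begin{lemma}\label{lem.dom}
There are $h_0,c>0$, depending only on $K$, such that $\mu_hP_t\preceq\mu_{he^{-ct}}$ for $0\le h\le h_0$ and $t\ge0$. Moreover, with $h(t)=h_0e^{-c(t-1)}$,
\[
 \mu_{-h(t)}\preceq P_t(-\one,\cdot)\preceq P_t(+\one,\cdot)\preceq\mu_{h(t)}\qquad\text{for }t\ge1 .
\]
\end{lemma}

\begin{proof}
Independently for each site, with probability at least $c$ its last ring in $(0,1]$ exists and is oblivious with sign $-1$. By Holley's inequality, $P_1(+\one,\cdot)\preceq\mu_{h_0}$ for a large enough constant $h_0$.

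For $0\le h\le h_0$ we have $p_v^h-p_v\ge ch$. So \eqref{eq.tilt} and Lemma~\ref{lem.russo} give $-\mu_h(Lg)\ge ch\cov_{\mu_h}(g,M)$ for increasing $g$. With this $c$, put $h_u=he^{-cu}$. For increasing $g$,
\[
 \frac d{du}\mu_{h_u}(P_{t-u}g)=-ch_u\cov_{\mu_{h_u}}(P_{t-u}g,M)-\mu_{h_u}(LP_{t-u}g)\ge0 .
\]
This proves the first claim, and hence the upper bound in the second. The lower bound follows by reversing all spins and fields.
\end{proof}

Together with \eqref{eq.dss}, the lemma gives
\begin{equation}\label{eq.decay}
 \P(w\in D_t)\le Ce^{-ct},\qquad\cov_\mu(M,P_t\sigma_w)\le\chi e^{-ct}.
\end{equation}
For the second bound, differentiate $\mu_h(P_t\sigma_w)\le\mu_{he^{-ct}}(\sigma_w)$ at $h=0$.

Let $\cM_h$ be the set of probability measures $\nu$ such that either $\nu/\mu$ is increasing and $\nu\preceq\mu_h$, or $\nu/\mu$ is decreasing and $\nu\succeq\mu_{-h}$.

\begin{lemma}\label{lem.local}
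Let $s\ge1$ and $h=h(s)$.
\begin{enumerate}[\upshape(i)]
\item Start the chain from $+\one$ or $-\one$, and insert finitely many extra Glauber updates at deterministic sites and times. Its law at any time $t\ge s$ belongs to $\cM_h$.
\item If $\nu\in\cM_h$ and the event $E$ depends only on the spins in $W$, then $\nu(E)\le e^{Ch|W|}\mu(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat increasing densities; the other case is symmetric. Part (i) is the censoring argument of Peres and Winkler (2013). An update at $z$ replaces the density $f$ by its conditional expectation given the spins off $z$, which is again increasing. The update lowers the mean of any increasing $g$, because $f$ and $g$ are positively correlated given those spins. So extra updates only lower the law, and Lemma~\ref{lem.dom} applies.

For (ii), the density of the marginal of $\nu$ on $W$ is increasing. Its maximum is therefore
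\[
 \frac{\nu(\sigma|_W\equiv1)}{\mu(\sigma|_W\equiv1)}\le\frac{\mu_h(\sigma|_W\equiv1)}{\mu(\sigma|_W\equiv1)}.
\]
The derivative of $\log\mu_h(\sigma|_W\equiv1)$ in $h$ is $\mu_h(M\mid\sigma|_W\equiv1)-\mu_h(M)$. Pin the sites of $W$ one at a time. Pinning $v$ raises the mean of $M$ by $\cov(M,\sigma_v)/(2\P(\sigma_v=1))$, computed under the earlier pinnings. This is at most $C$ by \eqref{eq.dss}, so the derivative is at most $C|W|$.
\end{proof}

\section{Decay of the update support}\label{sec.support}

Let $\cT_t(v)$ be the set of sites $w$ for which the function $y\mapsto\Phi_t(y)(w)$ depends on the coordinate $y(v)$. The sites $v$ with $\cT_t(v)\ne\emptyset$ form the \emph{update support} of Lubetzky and Sly (2013).

\begin{theorem}\label{thm.support}
For all $v\in V$ and $t\ge0$, $\E|\cT_t(v)|\le Ce^{-ct}$.
\end{theorem}

Since $\cT_t(v)\subset D_t$, on a lattice this follows from \eqref{eq.decay} and a union bound over a ball. In general, balls may grow faster than the density of $D_t$ decays. We show instead that $D_t$ is very unlikely to contain large clumps, and that small clumps die quickly.

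Throughout this section $s$ is an integer, sufficiently large in terms of $K$. It does not depend on $n$. We set
\[
 h=h(s),\qquad p=s^6,\qquad q=s^3,\qquad T_1=(\log s)^2,\qquad T_2=(\log s)^3,
\]
and $\|g\|_*=\sup_{\nu\in\cM_h}\|g\|_{L^p(\nu)}$. Constants do not depend on $s$ until $s$ is fixed at the end of the section. For a non-negative matrix $B$, let $\|B\|$ be the largest of its row sums and column sums.

\subsection{Moments of influences}

\begin{lemma}\label{lem.influence}
Let $B_T(v,w)=\|\nabla_vP_T\sigma_w\|_*$. There is $c_0=c_0(K)>0$ such that $\|B_T\|\le e^{-c_0T}$ for $T\in\{T_1,T_2\}$.
\end{lemma}

\begin{proof}
We begin in equilibrium. Let $A_r(T)$ be the matrix with entries $\|\nabla_vP_T\sigma_w\|_{L^r(\mu)}$. For increasing $g$, conditioning on the spins off $v$ and applying the FKG inequality gives
\[
 \cov_\mu(\sigma_v,g)\ge\mu\big(2p_v(1-p_v)\nabla_vg\big)\ge c\,\mu(\nabla_vg).
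\]
So $A_1(T)$ is bounded by $C$ times the symmetric matrix $\cov_\mu(\sigma_v,P_T\sigma_w)$. By \eqref{eq.decay}, $\|A_1(T)\|\le Ce^{-c_1T}$ for some $c_1>0$.

Let $\tau=C\log p$. By \eqref{eq.gradient}, and \eqref{eq.hyper} with $r=p/2$, we have $A_p(T+\tau)\le e^{C\tau}RA_4(T)$ entrywise. Also $\|g\|_4\le\|g\|_1^{1/7}\|g\|_8^{6/7}$, and $p\ge8$. Applying H\"older's inequality to the row and column sums yields
\[
 \|A_p(T+\tau)\|\le2e^{C\tau}\|A_1(T)\|^{1/7}\|A_p(T)\|^{6/7}.
\]
Thus $\alpha(T)=e^{c_1T}\|A_p(T)\|$ satisfies $\alpha(T+\tau)\le p^C\alpha(T)^{6/7}$. By Lemma~\ref{lem.cone}, $\alpha\le p^C$ on $[0,\tau]$. By induction, $\alpha(T)\le p^{7C}$ for all $T$.

Now let $\nu\in\cM_h$. We have $\nabla_vP_T\sigma_w(y)=2\P(E_y)$, where $E_y$ is the event that $\Phi_T(y^{v+})$ and $\Phi_T(y^{v-})$ differ at $w$. Put
\[
 \psi(y)=2\P\big(E_y,\ |\cC_T(w)|\le1/h\big).
\]
The event $E_y$ implies $v\in\cC_T(w)$. So Lemma~\ref{lem.cone} gives $\nabla_vP_T\sigma_w\le\psi+2he^{CT}R(v,w)$.

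Express $\psi^p$ using $p$ independent copies of the rings and marks. This writes it as a non-negative mixture of indicators of events, each of which depends on at most $p/h$ spins. By Lemma~\ref{lem.local}(ii), $\nu(\psi^p)\le e^{Cp}\mu(\psi^p)$. Therefore
\[
 \|B_T\|\le p^Ce^{-c_1T}+Che^{CT}.
\]
For $T\in\{T_1,T_2\}$ and large $s$, this is at most $e^{-c_1T/2}$.
\end{proof}

\subsection{Comparing the extreme chains}

We shall need to condition on the presence of certain rings, so we allow for the following modification. Let $F\subset V\times(0,\infty)$ be a deterministic finite set of points with distinct times. Define $X^{\pm,F}$ like $X^\pm$, except that at each $(z,u)\in F$ the spin at $z$ is set to $\pm1$. Let $D_t^F$ be the set where $X_t^{+,F}$ and $X_t^{-,F}$ differ. For $b:V\to[0,\infty)$ and $D\subset V$, write $b(D)=\sum_{u\in D}b(u)$.

\begin{lemma}\label{lem.compare}
Let $U:\Omega\to\R$ be increasing and let $b(u)=e\|\nabla_uU\|_*$. If $s\le t\le s^2$ and $|F|\le s^3$, then
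\[
 \E\Big(U(X_t^{+,F})-U(X_t^{-,F})-b(D_t^F)\Big)_+\le e^{-cs^5}\|U\|_\nabla .
\]
\end{lemma}

\begin{proof}
The function $\kappa(x,x')=\big(U(x')-U(x)-b(\{x\ne x'\})\big)_+$ is a cost, and $\kappa_u=(\nabla_uU-b(u))_+$. By Markov's inequality, $\nu(\kappa_u>0)\le e^{-p}$ for $\nu\in\cM_h$. Hence
\begin{equation}\label{eq.excess}
 \sum_u\|\kappa_u\|_{L^2(\nu)}\le e^{-p/2}\|U\|_\nabla\qquad\text{for }\nu\in\cM_h .
\end{equation}
We bound the expected cost of each link in $X_t^{-,F}\le X_t^-\le X_t^+\le X_t^{+,F}$.

For the middle link we use coupling from the past (Propp and Wilson 1996). Let $r=s^5$, and put $Y_\rho^\pm=\Phi_{(-\rho,t]}(\pm\one)$ for $0\le\rho\le r$. As $\rho$ grows, $Y_\rho^+$ decreases from $X_t^+$ and $Y_\rho^-$ increases from $X_t^-$.

A ring at $(v,-\rho)$ causes a jump of $Y^\pm$ whose expected cost is at most $\varphi_v(t+\rho,\pm\one)$, in the notation of Lemma~\ref{lem.path}. Moreover $P_{t+\rho}(\pm\one,\cdot)\in\cM_h$. By that lemma and \eqref{eq.excess}, the expected total cost of all the jumps is at most
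\[
 \sum_\pm\int_0^r\sum_v\varphi_v(t+\rho,\pm\one)\,d\rho\le4re^{C(t+r)}e^{-p/2}\|U\|_\nabla .
\]
By \eqref{eq.decay}, $\E\,\kappa(Y_r^-,Y_r^+)\le Ce^{-cr}\|U\|_\nabla$.

For the upper link, add the points of $F$ up to time $t$ one by one, in order of time. Suppose $(z,t')$ is added to the set $F'$ of earlier points. The two chains differ at time $t'$ at most at $z$, and neither is forced afterwards. By Lemma~\ref{lem.path} and Jensen's inequality, the expected cost of this step is at most
\[
 e^{Ct}\sum_uR(z,u)\big(\E\,\kappa_u^2(X_t^{+,F'})\big)^{1/2}.
\]
The kernel that sets a spin to $+1$ is at most $C$ times the kernel of a Glauber update at that site. By Lemma~\ref{lem.local}(i), the law of $X_t^{+,F'}$ is thus at most $C^{|F|}\nu$ for some $\nu\in\cM_h$. So the upper link has expected cost at most $2|F|C^{|F|}e^{Ct}e^{-p/2}\|U\|_\nabla$. The lower link is symmetric.

Since $p=s^6$ and $r=s^5$, the sum of these bounds is at most $e^{-cs^5}\|U\|_\nabla$.
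\end{proof}

\subsection{Absence of clumps}

Let $\cA$ be the set of weights $a:V\to[0,1]$ with $a(V)\le e^{\sqrt s}$.

\begin{lemma}\label{lem.clump}
If $2s\le t\le s^2$, $|F|\le s^3$ and $a\in\cA$, then $\|a(D_t^F)\|_{L^q(\P)}\le e^{CT_1}$.
\end{lemma}

\begin{proof}
Write $T=T_1$ and $\Theta(t)=\sup_{a\in\cA}\|a(D_t^F)\|_q$. We claim that
\begin{equation}\label{eq.theta}
 \Theta(t+T)\le\tfrac12\Theta(t)+e^{CT}\qquad\text{for }s\le t\le s^2 .
\end{equation}
Since $\Theta\le e^{\sqrt s}$, applying \eqref{eq.theta} $\lfloor s/T\rfloor$ times proves the lemma.

Fix $a\in\cA$. Let $\cF_t$ be generated by the rings and marks up to time $t$. Write $\cC(w)=\cC_{(t,t+T]}(w)$ and $\bar Z=\E[a(D_{t+T}^F)\mid\cF_t]$.

\medskip\noindent\emph{Step 1: The conditional mean.}
Let $U=\frac12\sum_wa(w)P_T\sigma_w$. The points of $F$ in $(t,t+T]$ can affect $w$ only if $\cC(w)$ contains one of their sites. So, by Lemma~\ref{lem.cone},
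\[
 \bar Z\le U(X_t^{+,F})-U(X_t^{-,F})+2|F|e^{CT}\le b(D_t^F)+Y+2|F|e^{CT}.
\]
Here $b$ is as in Lemma~\ref{lem.compare}, and $Y$ is the positive part appearing there.

We have $b\le\frac e2B_Ta$. Lemma~\ref{lem.influence} bounds both the row and the column sums of $B_T$, so $2b\in\cA$. Also $0\le Y\le e^{\sqrt s}$ and $\E Y\le2e^{CT+\sqrt s-cs^5}$, which give $\|Y\|_q\le1$. Powers of $s$ are absorbed by $e^T$, so
\[
 \|\bar Z\|_q\le\tfrac12\Theta(t)+e^{CT}.
\]

\medskip\noindent\emph{Step 2: Fluctuations.}
By Lemma~\ref{lem.cone} we can choose $m\le e^{CT}$ such that $\P(|\cC(w)|>m)\le e^{-s^5}$ for all $w$. Let
\[
 I_w=\one\{w\in D_{t+T}^F,\ |\cC(w)|\le m\},\qquad Z=\sum_wa(w)I_w .
\]
Then $\|a(D_{t+T}^F)-Z\|_q\le e^{\sqrt s-s^2}\le1$.

Condition on $\cF_t$, and fix $w_1,\dots,w_j$ with $j<q$. Explore their cones, revealing all rings and marks in $(t,t+T]$ at the sites of $W=\bigcup_i\cC(w_i)$. This determines $I_{w_1},\dots,I_{w_j}$, and leaves the law of the rings and marks outside $W$ unchanged.

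For a fixed set $W$, the events $\{\cC(w)\cap W=\emptyset\}$ and $\{\cC(w)\cap W=\emptyset,\ w\in D_{t+T}^F\}$ depend only on the rings and marks outside $W$. So the mean of $Z$, given what has been revealed, is at most
\[
 \bar Z+\sum_{u\in W}\sum_w\P(u\in\cC(w))\le\bar Z+2e^{CT}|W| .
\]
If $I_{w_1}\cdots I_{w_j}=1$, then $|W|\le qm$. Multiply by $\prod_ia(w_i)I_{w_i}$ and sum over the $w_i$ to get
\[
 \E[Z^{j+1}\mid\cF_t]\le(\bar Z+2qme^{CT})\,\E[Z^j\mid\cF_t].
\]
Hence $\|Z\|_q\le\|\bar Z\|_q+2qme^{CT}$. Together with Step 1, this proves \eqref{eq.theta}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.support}}

Let $T=T_2$ and $2s\le t\le s^2$. If $w\in\cT_{t+T}(v)$, then $w\in D_{t+T}$, and $\cC_{(t,t+T]}(w)$ contains a site of $\cT_t(v)$. Define
\begin{align*}
 U_z(y)&=\frac12\sum_w\E\big[\one\{z\in\cC_T(w)\}\Phi_T(y)(w)\big],\\
 \Psi_z^F&=U_z(X_t^{+,F})-U_z(X_t^{-,F}),
\end{align*}
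and write $\Psi_z=\Psi_z^\emptyset$. The function $U_z$ is increasing, $\Psi_z\le2e^{CT}$, and
\begin{equation}\label{eq.offspring}
 \E\big[|\cT_{t+T}(v)|\bigm|\cF_t\big]\le\sum_{z\in\cT_t(v)}\Psi_z .
\end{equation}

We first show that
\begin{equation}\label{eq.bad}
 \P(\Psi_z^F>1/2)\le2e^{-s^3}\qquad\text{whenever }|F|\le s^3 .
\end{equation}
Let $\ell(u)=\sum_w\P(z,u\in\cC_T(w))$, so that $\ell(V)\le2e^{CT}$ by Lemma~\ref{lem.cone}. The gradient $\nabla_uU_z$ is at most $\ell(u)$, and is also at most $\sum_w\nabla_uP_T\sigma_w$. Put $\rho=e^{-c_0T}$ and $a=\min(1,\ell/\rho)$. Then $a\in\cA$, and $\|\nabla_uU_z\|_*\le\rho\,a(u)$ by Lemma~\ref{lem.influence}. Lemmas~\ref{lem.compare} and~\ref{lem.clump} and Markov's inequality give
\[
 \P(\Psi_z^F>1/2)\le\big(4e\rho\,e^{CT_1}\big)^q+8e^{CT_2-cs^5}.
\]
Since $T_2/T_1\to\infty$ as $s\to\infty$, this proves \eqref{eq.bad}.

If $z\in\cT_t(v)$ then $v\in\cC_t(z)$, so a chain of some number $N$ of querying rings leads from $v$ to $z$. We sum over such chains using the multivariate Mecke formula (Last and Penrose 2018, Chapter 4). By \eqref{eq.query}, the chains of length $N$ starting at $v$ have total intensity at most $(Ct)^N/N!$.

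Suppose that rings with arbitrary marks are inserted at the points of a set $F$. The resulting extreme chains lie between $X^{-,F}$ and $X^{+,F}$, so the resulting value of $\Psi_z$ is at most $\Psi_z^F$. Therefore
\[
 \sum_z\P\big(z\in\cT_t(v),\ \Psi_z>1/2\big)\le2e^{Ct-s^3}+\sum_{N>s^3}\frac{(Ct)^N}{N!}\le e^{-s^2}.
\]
By \eqref{eq.offspring},
\[
 \E|\cT_{t+T}(v)|\le\tfrac12\E|\cT_t(v)|+e^{-s}.
\]
Lemma~\ref{lem.cone} gives $\E|\cT_{2s}(v)|\le e^{Cs}$. After $\lfloor(s^2-2s)/T\rfloor$ iterations we reach a time $t_0\le s^2$ at which $\max_v\E|\cT_{t_0}(v)|\le1/2$.

Now fix $s$. If $w\in\cT_{t+u}(v)$, then $\Phi_{(t,t+u]}(\cdot)(w)$ depends on some coordinate in $\cT_t(v)$. By independence, $t\mapsto\max_v\E|\cT_t(v)|$ is submultiplicative. It is bounded by a constant on $[0,t_0]$, and the theorem follows. \qed

\section{Cut-off at bounded susceptibility}\label{sec.cutoff}

In this section we prove Theorem~\ref{thm.general}.

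\subsection{Variance bound}

The next lemma combines an integration by parts of Bismut type with the principle that a function is weakly correlated with bits that are seldom needed to compute it. That principle underlies the revealment inequality of Schramm and Steif (2010).

\begin{lemma}\label{lem.reverse}
For all $g$, $y$ and $t\ge1$, $|\nabla P_tg(y)|^2\le Ce^{-ct}\var_y(g(X_t))$.
\end{lemma}

\begin{proof}
Let $X_r=\Phi_r(y)$, and fix a unit vector $a\in\R^V$. For $0<r\le1$, \eqref{eq.gradient} gives $\langle a,\nabla P_rf(y)\rangle^2\le C\,\E|\nabla f(X_r)|^2$ for all $f$. By the Riesz representation theorem there is $b_r:\Omega\to\R^V$ such that $\E|b_r(X_r)|^2\le C$ and
\begin{equation}\label{eq.riesz}
 \langle a,\nabla P_rf(y)\rangle=\E\langle b_r(X_r),\nabla f(X_r)\rangle\qquad\text{for all }f .
\end{equation}
We take the representative of least norm, which is continuous in $r$.

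Let $\omega_w^\pm\ge c$ be the rate of oblivious rings at $w$ with sign $\pm1$. List the oblivious rings in $(0,1]$ as $(w_i,r_i)$, in order of time, and let $\xi_i$ be their signs. Let $\mathcal G$ be generated by all the rings and marks except for these signs. Given $\mathcal G$, the variables $\hat\xi_i=\xi_i/\omega_{w_i}^{\xi_i}$ are independent, centered and bounded. Put
\[
 Z_i=\hat\xi_i\,b_{r_i}(X_{r_i-})(w_i).
\]
By the Mecke formula and \eqref{eq.riesz},
\begin{equation}\label{eq.ibp}
\begin{split}
 \E\Big[g(X_t)\sum_iZ_i\Big]&=\int_0^1\E\langle b_r(X_r),\nabla P_{t-r}g(X_r)\rangle\,dr\\
 &=\langle a,\nabla P_tg(y)\rangle .
\end{split}
\end{equation}

Call $(w,r)$ \emph{relevant} if $w\in\cC_{(r,1]}(z)$ for some coordinate $z$ on which $\Phi_{(1,t]}$ depends. This event is $\mathcal G$-measurable and is determined by the rings and marks after time $r$. By independence, Lemma~\ref{lem.cone} and Theorem~\ref{thm.support}, its probability is at most $Ce^{-ct}\sum_zR(w,z)\le Ce^{-ct}$.

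If $(w_i,r_i)$ is not relevant, then $X_t$ does not depend on $\xi_i$, and so $\E[g(X_t)Z_i\mid\mathcal G]=0$. We may therefore replace $\sum_iZ_i$ in \eqref{eq.ibp} by the sum $Z$ over the relevant rings. Given $\mathcal G$, the terms of $Z$ are martingale differences. Hence $\E Z=0$, and the Mecke formula gives
\[
 \E Z^2\le C\int_0^1\sum_w\E\big[b_r(X_r)(w)^2\big]\,\P\big((w,r)\text{ is relevant}\big)\,dr\le Ce^{-ct}.
\]
Apply the Cauchy--Schwarz inequality to $\cov(g(X_t),Z)$, and maximize over $a$.
\end{proof}

\begin{proposition}\label{prop.poincare}
If $\nu=P_t(x,\cdot)$ for some $x$ and $t$, or if $\nu=\mu$, then $\var_\nu(g)\le C\nu(\Gamma g)$ for all $g$.
\end{proposition}

\begin{proof}
Consider the integrand in \eqref{eq.variance}. For $u\ge1$, Lemma~\ref{lem.reverse} bounds it by
\[
 Ce^{-cu}\,\E_x\var\big(g(X_t)\mid X_{t-u}\big)\le Ce^{-cu}\var_\nu(g).
\]
So, for a large constant $u_0$, the range $u>u_0$ contributes at most $\frac12\var_\nu(g)$. By \eqref{eq.gradient}, the range $u\le u_0$ contributes at most $C\nu(|\nabla g|^2)\le C\nu(\Gamma g)$. The case $\nu=\mu$ follows by letting $t\to\infty$.
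\end{proof}

\subsection{The window in continuous time}

Pedrotti and Salez (2026, Theorem 1) proved that an inequality like Proposition~\ref{prop.poincare} forces a bounded window. We give a short proof of the version we need. Let $\delta(t)=\max_x\|P_t(x,\cdot)-\mu\|_{\TV}$.

\begin{lemma}\label{lem.window}
For all $t>0$ and $\gamma\ge0$, $\delta(t+\gamma)^2\,(1-\delta(t))\le e^{-c\gamma}$.
\end{lemma}

\begin{proof}
Fix $x$. Let $\nu=P_t(x,\cdot)$, $f=\nu/\mu$, $W=f/(1+f)$ and $m(t)=\mu(W)$. Since $\nu(W)=1-m$ and $\mu(W^2)+\nu(W^2)=1-m$, we have
\[
 \var_\mu(W)+\var_\nu(W)=m(1-2m).
\]
Since $\partial_tf=Lf$, reversibility gives
\[
 m'=\frac12\sum_{y,v}\mu(y)c_v(y)\big(2+f(y)+f(y^v)\big)(\nabla_vW(y))^2=\mu(\Gamma W)+\nu(\Gamma W).
\]
By Proposition~\ref{prop.poincare}, $m'\ge c\,m(1-2m)$. Thus $(1-2m)/(2m)$ decays at least at the exponential rate $c$.

Now $\min(1,f)\le2W$ gives $1-\|\nu-\mu\|_{\TV}\le2m$. By the Cauchy--Schwarz inequality,
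\[
 \|\nu-\mu\|_{\TV}^2\le\frac12\,\mu\Big(\frac{(f-1)^2}{1+f}\Big)=1-2m .
\]
It follows that $\|P_{t+\gamma}(x,\cdot)-\mu\|_{\TV}^2\le e^{-c\gamma}/(2m(t))\le e^{-c\gamma}/(1-\delta(t))$.
\end{proof}

Choose $t^\star$ with $\delta(t^\star)=1/2$. By \eqref{eq.decay}, $\delta(t)\le\P(D_t\ne\emptyset)\le Cne^{-ct}$, so $t^\star\le C\log n$.

A site with no ring in $(0,t]$ lies in $D_t$, so $\E M(X_t^+)-\E M(X_t^-)\ge2ne^{-t}$. One of these two means therefore differs from $\mu(M)$ by at least $ne^{-t}$. By Proposition~\ref{prop.poincare}, $M$ has variance at most $Cn$ under all three laws. Chebyshev's inequality gives $t^\star\ge\frac12\log n-C$.

Finally, Lemma~\ref{lem.window} gives, for $0\le\gamma<t^\star$,
\begin{equation}\label{eq.window}
 \delta(t^\star-\gamma)\ge1-4e^{-c\gamma},\qquad\delta(t^\star+\gamma)\le2e^{-c\gamma/2}.
\end{equation}

\subsection{Return to discrete time}\label{sec.discrete}

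We show that there is a cut-off at $t_n=nt^\star$ with window $n$. See Chen and Saloff-Coste (2013) for general comparisons of this kind.

\medskip\noindent\emph{Lower bound.}
The kernel $P_t$ is the average of $\Pi^N$ over a Poisson variable $N$ with mean $nt$. Take $t=t^\star-\gamma+1$. By Chebyshev's inequality, $\delta(t)\le d_n(t_n-\gamma n)+t/n$. Now apply \eqref{eq.window}.

\medskip\noindent\emph{Upper bound.}
The holding probabilities of $\Pi$ are at least a constant $\theta\in(0,1)$. Write $\Pi=\theta I+(1-\theta)\Pi_0$. Then $\Pi^j$ and $P_{j/n}$ are mixtures of the powers of $\Pi_0$. The weights are $\mathrm{Bin}(j,1-\theta)$ and $\mathrm{Poisson}(j(1-\theta))$, respectively. The ratio of these weights at $i$ is
\[
 \frac{\P(\mathrm{Poisson}(j\theta)=j-i)}{\P(\mathrm{Poisson}(j)=j)}\le C .
\]
So $\Pi^j(x,\cdot)\le CP_{j/n}(x,\cdot)$. We can thus write $\Pi^j(x,\cdot)=\nu_1+\nu_2$, where $0\le\nu_1\le C\mu$ and $\nu_2\ge0$ has mass at most $C\delta(j/n)$.

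The operator $\Pi$ is an average of orthogonal projections in $L^2(\mu)$. By Proposition~\ref{prop.poincare}, its spectrum on mean-zero functions lies in $[0,1-c/n]$. Applying this to the density of $\nu_1$ gives
\[
 d_n(j+i)\le C\delta(j/n)+Ce^{-ci/n}.
\]
By \eqref{eq.window}, $\limsup_nd_n(t_n+2\gamma n)\le Ce^{-c\gamma}$. This proves Theorem~\ref{thm.general}. \qed

\section{Fast mixing on transitive graphs}\label{sec.transitive}

We now prove Theorem~\ref{thm.converse}. Consider the Ising model on a transitive graph of degree $\Delta$ at inverse temperature $\beta$. We no longer assume that it is $K$-subcritical. In this section $c$ and $C$ are absolute constants. The formulas \eqref{eq.variance}, \eqref{eq.tilt} and \eqref{eq.dss} remain valid.

Let $\trel$ be the inverse of the spectral gap of $L$, and put
\[
 k=1+\beta\Delta,\qquad\lambda=\frac{\cE(M,M)}{\var_\mu(M)}=\frac{\mu(\sech^2S^v)}\chi .
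\]
Here we used $\var_\mu(M)=n\chi$, which holds by transitivity. Note that $\cE(M,M)\le n$ and $1/\trel\le\lambda\le1/\chi\le1$.

\subsection{Large interactions}

\begin{lemma}\label{lem.largek}
We have $\lambda\le C/k^2$.
\end{lemma}

\begin{proof}
We may assume that $\beta\Delta$ is large. Let $\mu'$ be the Ising measure on the graph with $v$ deleted. The marginal of $\mu$ off $v$ is proportional to $\mu'\cosh S^v$. By spin-flip symmetry and the first Griffiths inequality,
\[
 \mu'(\cosh S^v)=\mu'\Big(\prod_{u\sim v}(\cosh\beta+\sigma_u\sinh\beta)\Big)\ge(\cosh\beta)^\Delta .
\]
Hence $\mu(\sech^2S^v)\le(\cosh\beta)^{-\Delta}$. This proves the lemma when $\beta\ge1$.

Let $\beta<1$. The susceptibility is the mean cluster size in the random-cluster representation. That model dominates bond percolation with parameter $\tanh\beta$ (Grimmett 2006, Chapter 3). Explore the percolation cluster of $v$. Until $\Delta/2$ vertices have been found, the exploration dominates a branching process with offspring law $\mathrm{Bin}(\lceil\Delta/2\rceil,\tanh\beta)$. For large $\beta\Delta$ this process survives with probability at least $1/2$. So $\chi\ge\Delta/4$, and
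\[
 \lambda\le4\Delta^{-1}e^{-c\beta^2\Delta}\le C(\beta\Delta)^{-2}.\qedhere
\]
\end{proof}

\subsection{Lower bound on the mixing time}

\begin{proposition}\label{prop.lower}
Let $\Lambda\ge1$, and let $n$ be sufficiently large in terms of $\Lambda$. If $\delta(\Lambda\log n)\le1/4$, then $\lambda k\ge c/\Lambda^2$.
\end{proposition}

The idea is that the response of the magnetization to a weak initial field decays at rate at most $\lambda$. To justify linear response up to time $\Lambda\log n$, we replace $P_tM$ by a polynomial approximation that involves the semigroup only for much shorter times.

\begin{proof}
Since $\delta(t)\ge\frac12e^{-t/\trel}$, we have $\chi\le\trel=O(\log n)$. By Lemma~\ref{lem.largek}, $k=O(\sqrt{\log n})$. The notation $\tO$ hides powers of $\log n$, and implied constants may depend on $\Lambda$. Norms $\|\cdot\|_p$ are taken in $L^p(\mu)$.

\medskip\noindent\emph{Step 1: Local functions.}
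Define
\[
 \|g\|_{\loc}=\max_v\big(k\|\nabla_vg\|_\infty+\|\nabla_vg\|_\nabla\big).
\]
The discrete product rule gives
\[
 \nabla_vLg(y)=(L-I)\nabla_vg(y)+\sum_w\nabla_vp_w(y)\,\nabla_wg(y^v).
\]
Writing $K_vg$ for the last sum, Duhamel's formula reads
\[
 \nabla_vP_ug=e^{-u}P_u\nabla_vg+\int_0^ue^{-(u-r)}P_{u-r}K_vP_rg\,dr .
\]
We have $0\le\nabla_vp_w\le J(v,w)$ and $\|\nabla_vp_w\|_\nabla\le2kJ(v,w)$. Taking sup norms, summing over $v$ and applying Gronwall's inequality gives $\|P_ug\|_\nabla\le e^{ku}\|g\|_\nabla$. Using this bound in the same formula gives
\[
 \|P_ug\|_{\loc}\le e^{ku}\|g\|_{\loc}+Ck\int_0^ue^{k(u-r)}\|P_rg\|_{\loc}\,dr .
\]
Consequently,
\begin{equation}\label{eq.loc}
 \|P_ug\|_{\loc}\le e^{Cku}\|g\|_{\loc}.
\end{equation}

Call $g$ \emph{local} if $\|g\|_{\loc}\le n^{1/20}$. Put $\Xi g=\sum_v2p_v(1-p_v)\nabla_vg$, so that $\mu(\Xi g)=\cE(M,g)$. If $g$ is local, then flipping one spin changes each of $\Gamma g$ and $\Xi g$ by at most $Cn^{1/10}$.

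\medskip\noindent\emph{Step 2: Moments.}
If $p\ge2$ is a power of two, then
\begin{equation}\label{eq.moment}
 \|f-\mu(f)\|_p^2\le p^2\trel\|\Gamma f\|_{p/2}.
\end{equation}
This is a standard consequence of the Poincar\'e inequality (compare Aida and Stroock 1994). Indeed, let $\mu(f)=0$ and $p\ge4$. Apply the Poincar\'e inequality to $|f|^{p/2}$, charging each transition to the endpoint at which $|f|$ is larger. We get
\[
 \|f\|_p^p\le\|f\|_{p/2}^p+\tfrac14p^2\trel\,\mu\big(|f|^{p-2}\Gamma f\big).
\]
By H\"older's inequality, $\|f\|_p^2\le\|f\|_{p/2}^2+\frac14p^2\trel\|\Gamma f\|_{p/2}$. Now \eqref{eq.moment} follows by induction.

In particular, if $g$ is local and $p\le n^{1/20}$, then
\begin{equation}\label{eq.conc}
 \|\Gamma g-2\cE(g,g)\|_p\le n^{0.7},\qquad\|\Xi g-\cE(M,g)\|_p\le n^{0.7}.
\end{equation}

\medskip\noindent\emph{Step 3: Polynomial approximation.}
Let $\varepsilon>0$ be a small absolute constant, and set
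\[
 \tau=\frac1k,\qquad\ell=\lceil k\Lambda\log n\rceil,\qquad N=\varepsilon\log n,\qquad\eta=2e^{-N^2/(2\ell+2)}.
\]
For large $n$,
\begin{equation}\label{eq.eta}
 \frac{c\log n}{\Lambda k}\le\log\frac1\eta\le\frac{\log n}{40}.
\end{equation}

Let $\mathsf T_i$ be the Chebyshev polynomials and let $(Z_j)$ be simple random walk on $\mathbb Z$ from $0$. As in Carne (1985), $x^j=\E\,\mathsf T_{|Z_j|}(x)$. For $j\le\ell+1$, put
\[
 f_j(x)=\E\big[\mathsf T_{|Z_j|}(x)\one\{|Z_j|\le N\}\big].
\]
On $[-1,1]$ we have $|f_j|\le1$ and $|f_j(x)-x^j|\le\eta$. The degree of $f_j$ is at most $N$, and the absolute values of its coefficients sum to at most $3^N$. Define
\[
 g_j=f_j(P_\tau)M,\qquad r_j=P_\tau g_j-g_{j+1}.
\]
By \eqref{eq.loc}, if $\varepsilon$ is small enough, then $r_j$ and $P_ug_j$ are local for all $u\le\tau$.

These functions have mean zero. By the spectral theorem, $\cE(P_ug_j,P_ug_j)\le n$ and $\cE(r_j,r_j)\le4\eta^2n$. Let $p$ be a power of two in $[1/\eta,2/\eta]$. Then \eqref{eq.moment} and \eqref{eq.conc} give
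\begin{equation}\label{eq.errors}
 \|\Gamma(P_ug_j)\|_p\le3n,\qquad\|r_j\|_{2p}^2\le4p^2\trel(8\eta^2n+n^{0.7})=\tO(n).
\end{equation}

\medskip\noindent\emph{Step 4: A tilted start.}
Let $h=(\eta n\chi)^{-1/2}$, and start the chain from $\mu_h$. The function $\psi(x)=\log\mu(e^{xM})$ satisfies $\psi(0)=\psi'(0)=0$, and $0\le\psi''\le n\chi$ by \eqref{eq.dss}. With $p'=p/(p-1)$,
\[
 \log\|\mu_h/\mu\|_{p'}\le\psi(p'h)-\psi(h)\le(p'-1)p'h^2n\chi\le4 .
\]
By H\"older's inequality,
\begin{equation}\label{eq.transfer}
 \E|f(X_u)|\le e^4\|f\|_p\qquad\text{for all }f\text{ and all }u\ge0 .
\end{equation}

\medskip\noindent\emph{Step 5: The effect of mixing.}
Write $Y_i=X_{i\tau}$. Since $g_0=M$,
\[
 M(Y_\ell)-g_\ell(Y_0)=\sum_{j<\ell}\big[g_j(Y_{\ell-j})-P_\tau g_j(Y_{\ell-j-1})\big]+\sum_{j<\ell}r_j(Y_{\ell-j-1}).
\]
By \eqref{eq.variance}, \eqref{eq.errors} and \eqref{eq.transfer}, each of the $2\ell=\tO(1)$ terms has second moment $\tO(n)$. Hence $\E(M(Y_\ell)-g_\ell(Y_0))^2=\tO(n)$.

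Under $\mu$, we have $|M|\le2\sqrt{n\chi}$ with probability at least $3/4$. Since $\delta(\ell\tau)\le1/4$, the bound $|M(Y_\ell)|\le2\sqrt{n\chi}$ holds with probability at least $1/2$ given any value of $Y_0$. Therefore $\mu_h(|g_\ell|)=\tO(\sqrt n)$. The same argument applies to $g_{\ell+1}$. As $P_\tau g_\ell=g_{\ell+1}+r_\ell$, we conclude that
\begin{equation}\label{eq.small}
 |\mu_h(g_\ell-P_\tau g_\ell)|=\tO(\sqrt n).
\end{equation}

\medskip\noindent\emph{Step 6: Linear response.}
We have $p_v^h-p_v=2hp_v(1-p_v)+O(h^2)$ and $h\le n^{-1/2+1/80}$. By \eqref{eq.tilt}, \eqref{eq.conc} and \eqref{eq.transfer},
\begin{align*}
 \mu_h(g_\ell-P_\tau g_\ell)&=h\int_0^\tau\mu_h(\Xi P_ug_\ell)\,du+O(h^2n^{21/20})\\
 &=h\int_0^\tau\cE(M,P_ug_\ell)\,du+O(\sqrt n)\\
 &=h\,\mu\big(M\,(I-P_\tau)g_\ell\big)+O(\sqrt n).
\end{align*}
The spectral measure of $M$ for $-L$ has mass $n\chi$, has mean $\lambda$ once normalized, and is supported on $[1/\trel,\infty)$. By Jensen's inequality and the bound $|f_\ell(x)-x^\ell|\le\eta$,
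\[
 \mu\big(M\,(I-P_\tau)g_\ell\big)\ge n\chi\big[(1-e^{-\tau/\trel})e^{-\lambda\ell\tau}-\eta\big].
\]
Now $hn\chi=\eta^{-1/2}\sqrt{n\chi}$ and $\trel/\tau=\tO(1)$. Comparison with \eqref{eq.small} gives $\eta^{-1/2}e^{-\lambda\ell\tau}=\tO(1)$. Since $\ell\tau\le2\Lambda\log n$, \eqref{eq.eta} yields
\[
 2\lambda\Lambda\log n\ge\frac{c\log n}{\Lambda k}-O(\log\log n).
\]
The last term is negligible because $k=O(\sqrt{\log n})$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm.converse} and~\ref{thm.transitive}]
If $\beta_n\Delta_n$ and $\chi$ are bounded, then $\tmix(n)=O(n\log n)$ by Theorem~\ref{thm.general}.

Conversely, suppose that $\tmix(n)=O(n\log n)$. Then $d_n(3\tmix(n))\le1/8$ (Levin and Peres 2017, Section 4.5). Since $P_t$ is a Poisson mixture of the powers of $\Pi$, there is a constant $\Lambda$ such that $\delta(\Lambda\log n)\le1/4$ for large $n$. By Proposition~\ref{prop.lower} and Lemma~\ref{lem.largek},
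\[
 c/\Lambda^2\le\lambda k\le C/k .
\]
So $k$ is bounded, and hence so is $\chi\le1/\lambda$. This proves Theorem~\ref{thm.converse}. The models are then $K$-subcritical for a fixed $K$, and Theorem~\ref{thm.transitive} follows from Theorem~\ref{thm.general}.
\end{proof}

\section{Conjectures}\label{sec.conj}

Our arguments leave the following statements open.
\begin{enumerate}[\upshape(i)]
\item Under the hypotheses of Theorem~\ref{thm.transitive}, $\tmix(n)=(\frac12+o(1))\,\trel\,n\log n$, where $\trel$ is the continuous-time relaxation time.
\item For $K$-subcritical models in zero field, $t^\star$ is within $O(1)$ of the time at which $\sum_v(\E X_t^+(v))^2=1$. Lubetzky and Sly (2017) proved this on graphs with $\beta\Delta$ small.
\item On transitive graphs there is a cut-off as soon as $\tmix(n)/(n\,\trel)\to\infty$. This is the product condition of Peres. It would allow the temperature to approach its critical value, as in Ding, Lubetzky and Peres (2009).
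\end{enumerate}

\section*{References}
\begingroup\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{2pt}}
\item Aida, S. and D. Stroock. 1994. \emph{Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities}, Math. Res. Lett. \textbf{1}.
\item Bauerschmidt, R. and B. Dagallier. 2024. \emph{Log-Sobolev inequality for near critical Ising models}, Comm. Pure Appl. Math. \textbf{77}; arXiv:2202.02301.
\item Bubley, R. and M. Dyer. 1997. \emph{Path coupling: a technique for proving rapid mixing in Markov chains}, Proc. 38th FOCS.
\item Carne, T. K. 1985. \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. \textbf{109}.
\item Chen, G.-Y. and L. Saloff-Coste. 2013. \emph{Comparison of cutoffs between lazy walks and Markovian semigroups}, J. Appl. Probab. \textbf{50}.
\item Chen, Y. and R. Eldan. 2022. \emph{Localization schemes: a framework for proving mixing bounds for Markov chains}, Proc. 63rd FOCS.
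\item Diaconis, P. and L. Saloff-Coste. 1996. \emph{Logarithmic Sobolev inequalities for finite Markov chains}, Ann. Appl. Probab. \textbf{6}.
\item Ding, J., E. Lubetzky and Y. Peres. 2009. \emph{The mixing time evolution of Glauber dynamics for the mean-field Ising model}, Comm. Math. Phys. \textbf{289}.
\item Ding, J., J. Song and R. Sun. 2023. \emph{A new correlation inequality for Ising models with external fields}, Probab. Theory Related Fields \textbf{186}; arXiv:2107.09243.
\item Fisher, M. E. 1967. \emph{Critical temperatures of anisotropic Ising lattices. II. General upper bounds}, Phys. Rev. \textbf{162}.
\item Grimmett, G. 2006. \emph{The Random-Cluster Model}, Springer.
\item Last, G. and M. Penrose. 2018. \emph{Lectures on the Poisson Process}, Cambridge University Press.
\item Levin, D. A., M. J. Luczak and Y. Peres. 2010. \emph{Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability}, Probab. Theory Related Fields \textbf{146}; arXiv:0712.0790.
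\item Levin, D. A. and Y. Peres. 2017. \emph{Markov Chains and Mixing Times}, 2nd ed., American Mathematical Society.
\item Lubetzky, E. and A. Sly. 2013. \emph{Cutoff for the Ising model on the lattice}, Invent. Math. \textbf{191}.
\item Lubetzky, E. and A. Sly. 2014. \emph{Cutoff for general spin systems with arbitrary boundary conditions}, Comm. Pure Appl. Math. \textbf{67}.
\item Lubetzky, E. and A. Sly. 2016. \emph{Information percolation and cutoff for the stochastic Ising model}, J. Amer. Math. Soc. \textbf{29}.
\item Lubetzky, E. and A. Sly. 2017. \emph{Universality of cutoff for the Ising model}, Ann. Probab. \textbf{45}; arXiv:1407.1761.
\item Mossel, E. and A. Sly. 2013. \emph{Exact thresholds for Ising--Gibbs samplers on general graphs}, Ann. Probab. \textbf{41}.
\item OpenAI. 2026. \emph{Cutoff throughout the high-temperature Sherrington--Kirkpatrick phase}, preprint, \texttt{github.com/openai/math}.
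\item Pedrotti, F. and J. Salez. 2025. \emph{A new cutoff criterion for non-negatively curved chains}, arXiv:2501.13079.
\item Pedrotti, F. and J. Salez. 2026. \emph{The local product condition implies cutoff}, arXiv:2607.05345.
\item Peres, Y. and P. Winkler. 2013. \emph{Can extra updates delay mixing?}, Comm. Math. Phys. \textbf{323}.
\item Propp, J. G. and D. B. Wilson. 1996. \emph{Exact sampling with coupled Markov chains and applications to statistical mechanics}, Random Structures Algorithms \textbf{9}.
\item Schramm, O. and J. E. Steif. 2010. \emph{Quantitative noise sensitivity and exceptional times for percolation}, Ann. of Math. \textbf{171}.
\item Sly, A. and S. Yang. 2026. \emph{Information percolation and cutoff for Potts Glauber dynamics}, arXiv:2608.26259.
\end{list}
\endgroup

\end{document}
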